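# Cremona groups of rank at least three are free products

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every field $k$ and every $n\ge 3$, the Cremona group $\mathrm{Cr}_n(k)$ is a nontrivial free product, with infinitely many factors generated by Bertini involutions. Hence no Cremona group of rank at least two is simple, over any field. For $n\geq 3$ the group is acylindrically hyperbolic and has automorphisms that are not composed of inner and field automorphisms. The proof uses no minimal model program, no boundedness of Fano varieties and no resolution of singularities beyond surfaces.

## 1. Introduction

Let $\mathrm{Cr}_n(k)$ be the group of birational transformations of $\mathbb P^n_k$. Blanc and Zimmermann [BZ] proved that it is topologically simple for the Zariski topology when $k$ is infinite. They asked whether it is simple as an abstract group when $n\ge3$. Over a finite field the topology is discrete, so the topological question was also left open there.

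The best previous results are as follows.

* The group $\mathrm{Cr}_2(k)$ is never simple (Cantat–Lamy [CL], Lonjou [Lo]). If $k$ is perfect and has a Galois extension of degree 8, it is a free product with Bertini involutions as factors (Lamy–Zimmermann [LZ]).
* For $n\ge3$ and $k\subset\mathbb C$, the group $\mathrm{Cr}_n(k)$ is not simple (Blanc–Lamy–Zimmermann [BLZ]). Further quotients over $\mathbb C$ are due to Blanc–Yasinsky [BY] and, for $n\geq4$, to Blanc–Schneider–Yasinsky [BSY], who obtain free groups. These proofs use the Sarkisov program and Birkar's boundedness theorem.
* Lin and Shinder [LS1, LS2] construct surjections $\mathrm{Cr}_n(k)\to\mathbb Z$ for $n=3$ over number fields and various function fields, for $n\ge4$ in characteristic zero, and for $n\ge5$ over infinite fields.
* Zikas [Zi] proved that $\mathrm{Cr}_3(\mathbb C)$ is a free product, and deduced that it has automorphisms not generated by inner and field automorphisms.

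To my knowledge, simplicity remained open over finite fields for every $n\ge3$, and over algebraically closed fields of positive characteristic for $n=3,4$. No free product decomposition was known for any $n\ge4$, even over $\mathbb C$.

**Theorem A.** *Let $k$ be any field and $n\ge3$. There are a subgroup $G_0\subset \mathrm{Cr}_n(k)$ and involutions $\beta_j$, indexed by a set $J$ of cardinality $\max(|k|,\aleph_0)$, such that*
$$\mathrm{Cr}_n(k)=G_0*\Big(\mathop{\ast}_{j\in J}\langle\beta_j\rangle\Big).$$
*The group $G_0$ contains all transformations of degree less than $3(n+1)$, and in particular $\mathrm{PGL}_{n+1}(k)$. Each $\beta_j$ is a Bertini involution of the plane over $k(s_1,\dots,s_{n-2})$.*

**Corollary B.** *Let $k$ be any field.*

1. *For $n\ge2$, the group $\mathrm{Cr}_n(k)$ is not simple. It is topologically simple for the Zariski topology if and only if $k$ is infinite.*

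*For $n\ge3$, moreover:*

2. *$\mathrm{Cr}_n(k)$ is acylindrically hyperbolic, and is neither perfect, Hopfian nor co-Hopfian. It has a subgroup of index two that surjects onto every group of cardinality at most $|J|$.*
3. *It has a nonabelian free normal subgroup meeting $\mathrm{PGL}_{n+1}(k)$ trivially. None of its nontrivial normal subgroups is simple. In particular, the normal closure of $\mathrm{PGL}_{n+1}(k)$ is not simple.*
4. *The symmetric group of $J$ embeds in $\mathrm{Aut}(\mathrm{Cr}_n(k))$, so that no nontrivial permutation is a composition of inner and field automorphisms.*

The theorem does not decide whether $\mathrm{Cr}_3(\mathbb C)$ is generated by involutions.

**Method.** Let $T$ be a del Pezzo surface of degree 1 and Picard rank 2 over a subfield of the function field. The linear systems whose class on $T$ is proportional to $K_T$ form a hyperplane, or *wall*, in the cone of all linear systems. For suitable $T$ we show that a system on the wall determines $T$. So distinct walls never cross, and they are arranged like the edges of a tree.

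The use of Bertini involutions as free factors comes from [LZ] and [Zi]. The picture of links as walls comes from [HM] and [BLZ], and the passage from nested walls to trees from Dunwoody [Du]. Section 5 is a version of Pukhlikov's counting of multiplicities [Pu]; for related inequalities at $cA_1$ points in characteristic zero, see [KOPP]. The main new ingredient is Proposition 6.1, a rigidity statement valid over a base of any dimension and in any characteristic. It lets us work with walls directly, without factoring birational maps.

## 2. Conventions

Let $\mathbb F$ be the prime field of $k$, and put
$$r=n-2\ge1,\qquad L=\bar k(s_1,\dots,s_r),\qquad \mathbb K=L(x,y).$$
All geometry takes place over $\bar k$. We identify $G=\mathrm{Cr}_n(k)$ with $\mathrm{Aut}_k\,k(s_1,\dots,s_r,x,y)$ and let it act on $\mathbb K$.

A *divisorial valuation* of a function field over $\bar k$ is the order of vanishing along a prime divisor of a normal projective model. Such a model is smooth in codimension one, so the order $\mathrm{ord}_v\,\omega$ of a rational pluricanonical form is defined. We use two standard facts, valid in all characteristics.

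* The restriction of a divisorial valuation $v$ of $\mathbb K$ to $L$ is trivial or a positive multiple of a divisorial valuation.
* If one repeatedly blows up the centre of $v$, the centre becomes a divisor after finitely many steps (Zariski; [KM, Lemma 2.45]).

We also use the theory of weak del Pezzo surfaces $Y$ of degree 1 in arbitrary characteristic [De]. One has $H^1(Y,-mK_Y)=0$ for $m\ge0$. The system $|-K_Y|$ is a pencil with one simple base point, and $|-2K_Y|$ is base point free. The anticanonical model contracts the $(-2)$-curves to rational double points. If there are no $(-2)$-curves, $|-2K_Y|$ defines a separable double cover of a quadric cone. Its deck transformation is the *Bertini involution*, which acts by $-1$ on $K_Y^\perp$.

## 3. A family of del Pezzo surfaces

The smooth points of the cuspidal cubic $C\colon y=x^3$ are the points $(\tau,\tau^3)$, and $\tau$ identifies $\mathrm{Pic}^0(C)$ with the additive group. Blow up eight such points $\tau_1,\dots,\tau_8$; repeated values stand for infinitely near points along $C$. The strict transform of $C$ is an irreducible anticanonical curve of self-intersection 1, so the surface is weak del Pezzo.

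Put $\sigma=\sum\tau_i$. Up to sign, the classes of square $-2$ in $K^\perp$ and their restrictions to $C$ are the following 120 pairs.

| class | linear form |
|---|---|
| $e_i-e_j$ | $\tau_i-\tau_j$ |
| $\ell-e_i-e_j-e_h$ | $\tau_i+\tau_j+\tau_h$ |
| $2\ell-\sum e+e_i+e_j$ | $\sigma-\tau_i-\tau_j$ |
| $3\ell-\sum e-e_i$ | $\sigma+\tau_i$ |

In every characteristic these forms are nonzero and pairwise non-proportional. A *relation* of a monic polynomial of degree 8 is one of these forms that vanishes on its roots.

A $(-2)$-curve is disjoint from the strict transform of $C$, so it gives a relation. Hence, if the relations correspond to mutually orthogonal classes, the anticanonical model has only $A_1$ singularities. If there is no relation, the eight points are in general position.

**Lemma 3.1.** *Let $B\subset\mathbb A^m_{\mathbb F}$ be closed of codimension at least 2, and let $b\in\mathbb F^m\setminus B$. Let $q\in\mathbb F[t]$ and $\Phi\in\mathbb F[z_1,\dots,z_m]$ be nonzero. There is $c\in\mathbb F[t]^m$ with*
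$$c\equiv b \pmod q,\qquad c(\mathbb A^1)\cap B=\emptyset,\qquad \Phi(c)\ne0.$$
*The first two properties persist when any multiple of a certain nonzero polynomial is added to $c_m$.*

*Proof.* We use induction on $m$, the case $m=0$ being trivial. Project to the first $m-1$ coordinates. The closed set $B'$ of points whose whole fibre lies in $B$ has codimension at least 2 and does not contain the image $b'$ of $b$. Every other fibre contains at most $d$ points of $B$, for some fixed $d$. The image of $B$ lies in the zero set of a nonzero polynomial $\Phi'$.

Replace $q$ by a multiple that vanishes at the finitely many closed points whose residue field has at most $d$ elements. Apply induction to $B'$, $b'$, $q$ and the product of $\Phi'$ with a nonzero coefficient of $\Phi$, viewed as a polynomial in $z_m$. This gives $c'=(c_1,\dots,c_{m-1})$.

Impose $c_m\equiv b_m\pmod q$. The only other closed points where $(c',c_m)$ could meet $B$ are the finitely many remaining zeros of $\Phi'(c')$. At each of them, some value of $c_m$ in the residue field avoids $B$. By the Chinese remainder theorem, a whole congruence class of polynomials $c_m$ works. Only finitely many of them give $\Phi(c)=0$. ∎

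**Lemma 3.2.** *There are $N\ge1$ and*
$$P_t(\tau)=\tau^8+c_1(t)\tau^7+\dots+c_8(t)\in\mathbb F[t][\tau],\qquad \deg c_i\le iN,$$
*with the following properties. Write $P_\infty=\lim_{t\to\infty}t^{-8N}P_t(t^N\tau)$.*

1. *For $t_0\in\bar k$, the polynomial $P_{t_0}$ has at most one relation, and $P_0$ has none.*
2. *$P_\infty$ has distinct roots, and its relations are mutually orthogonal.*
3. *For every nonconstant $\varphi\in\bar k[s_1,\dots,s_r]$, the polynomial $P_\varphi$ is irreducible over $L$.*

*Proof.* The monic polynomials with at least two relations form a closed set $B\subset\mathbb A^8_{\mathbb F}$ of codimension 2. Let $b$ be the minimal polynomial of a normal basis generator of a Galois extension of $\mathbb F$ of degree 8. It is irreducible, and its roots are linearly independent over $\mathbb F$, so it has no relation.

Apply Lemma 3.1 with $q=t$. As last coordinate take $c_7$ if the characteristic is not 7, and $c_8$ otherwise. This gives (1). For large $N$ we can modify that coordinate so that $P_\infty=\tau^8-\tau$, respectively $P_\infty=\tau^8-1$. In both cases the roots are distinct and $\sigma=0$.

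Consider $\tau^8-\tau$. No two distinct roots sum to zero. The relations are therefore $\sigma+\tau_i$ for the root $\tau_i=0$, and possibly some triples of seventh roots of unity with sum zero. Two such triples cannot share two elements. They cannot be disjoint either, since the remaining seventh root of unity would then be zero. So they share exactly one element, and the classes are mutually orthogonal.

Consider $\tau^8-1$ in characteristic 7. If $1+\zeta+\zeta'=0$ with $\zeta^8=\zeta'^8=1$, Frobenius gives $1+\zeta^{-1}+\zeta'^{-1}=0$. Then $\zeta\zeta'=1$ and $\zeta$ has order 3, which is impossible. The only relations come from the four pairs of opposite roots, and their classes are orthogonal. This proves (2).

The polynomial $P_t$ is irreducible over $\mathbb F(t)$ because $P_0$ is irreducible. By Hensel's lemma at the simple root 1 of $P_\infty$, it has a root $\tau$ in $\mathbb F((1/t))$. So the perfect field $\mathbb F$ is algebraically closed in $\mathbb F(t,\tau)$, and $P_t$ is irreducible over $\bar k(t)$.

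If $r=1$, the polynomial $\varphi(s)-t$ is irreducible over $\bar k((1/t))$ by its Newton polygon, hence over $\bar k(t,\tau)$. Comparing degrees gives (3). For $r>1$, restrict a factorisation of $P_\varphi$ to a line on which $\varphi$ is nonconstant. ∎

**Proposition 3.3.** *There is a flat projective family $\mathcal X\to\mathbb P^1_t$ of del Pezzo surfaces of degree 1 with at most $A_1$ singularities, whose generic fibre is smooth and is the blow-up of the plane along $\{y=x^3,\ P_t(x)=0\}$. Let $\mathcal N=-K_{\mathcal X/\mathbb P^1}$ and let $F$ be the class of a fibre. Then $\mathcal L=\mathcal N+6NF$ is ample, and*
$$\mathcal N^2\cdot\mathcal L=-2N. \tag{3.1}$$

*Proof.* Form the $\mathbb P^2$-bundle over $\mathbb P^1$ with fibre coordinates $x/t^N$, $y/t^{3N}$ near $t=\infty$. The equations $y-x^3=P_t(x)=0$ define a relative complete intersection of degree 8. Its blow-up is flat over $\mathbb P^1$ and commutes with passage to fibres.

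Roots of $P_{t_0}$ have multiplicity at most 2. So each fibre has at most $A_1$ points, and its minimal resolution is the weak del Pezzo surface described above. By the vanishing of $H^1$, the relative anticanonical algebra is locally free and commutes with base change. Let $\mathcal X$ be its $\mathrm{Proj}$. The fibres are the anticanonical models, which have at most $A_1$ points by Lemma 3.2.

Give $x,y,c_i$ the weights $1,3,i$. The polynomial $(\tau-c_1)P_t(\tau)$ has no term in $\tau^8$. So it equals $u_1(\tau,\tau^3)$ for a plane cubic $u_1(x,y)=y^3+\cdots$ of weight 9. The cubic $u_0=y-x^3$ has weight 3, and $dx\wedge dy$ has weight 4. Hence $u_0$ and $u_1$ define sections of $\mathcal N-NF$ and $\mathcal N+5NF$ that span the anticanonical pencil on every fibre.

Their common zero scheme is a section $\Sigma$, lying in the smooth locus of the family. The determinant of its normal bundle is $\mathcal N|_\Sigma$, so
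$$\mathcal N\cdot\Sigma=(\mathcal N-NF)\cdot\Sigma+(\mathcal N+5NF)\cdot\Sigma.$$
Thus $\mathcal N\cdot\Sigma=-4N$. Since $\Sigma=\mathcal N^2+4N\,\mathcal N F$, we get $\mathcal N^3=-8N$, which gives (3.1).

The base locus of $|\mathcal N+5NF|$ lies in $\Sigma$, where this class has degree $N>0$. So it is nef. It is also relatively ample, so adding $NF$ makes it ample. ∎

We need a nonconstant projective invariant of the eight points. Write $[abc]$ for the determinant of three of them. Consider the cross-ratios
$$\frac{[abc]\,[ade]}{[abd]\,[ace]}$$
for all choices of five distinct points. Their elementary symmetric functions are projective invariants of the unordered configuration, and lie in $\bar k(t)$.

The product $\prod(\tau_i+\tau_j+\tau_h)$ is a section of $\mathcal O_{\mathbb P^1}(56N)$, so it vanishes at some $t_0\in\mathbb P^1$. By Lemma 3.2 the eight points are distinct at $t_0$. No four are collinear, since they lie on $C$. So some nonzero cross-ratio specialises to $0$ and is nonconstant.

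Therefore one of the symmetric functions is nonconstant. Fix such a function $I(t)\in\bar k(t)$, and let $e\ge1$ be its degree.

## 4. The surfaces $T_j$ have no symmetries

Let $J$ be the set of pairs $j=(D,c)$, where $c\in k$ and $D\equiv3\pmod4$ is a prime larger than $e$, $2r+2$ and $\operatorname{char}k$. Then $D-1$ is not a prime power, and $|J|=\max(|k|,\aleph_0)$. Put
$$\varphi_j=\sum_{i=1}^r\big(s_i^D+s_i^{2i+1}+s_i^{2i}\big)+c\,s_1 .$$

Let $T_j$ be the base change of $\mathcal X$ to $L$ given by $t=\varphi_j$. It is a smooth del Pezzo surface of degree 1 with function field $\mathbb K$. By Lemma 3.2 it is the blow-up of $\mathbb P^2_L$ at a closed point $z_j$ of degree 8. It is defined over $k(s_1,\dots,s_r)$, so its Bertini involution $\beta_j$ lies in $G$.

Let $\ell$ be the class of a line and put $\xi=\ell+3K_{T_j}$. Then
$$\mathrm{Pic}\,T_j=\mathbb ZK_{T_j}\oplus\mathbb Z\xi,\qquad K_{T_j}^2=1,\quad K_{T_j}\cdot\xi=0,\quad \xi^2=-8,\quad\beta_j\xi=-\xi. \tag{4.1}$$
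Write $ds=ds_1\wedge\dots\wedge ds_r$.

**Lemma 4.1.** *Let $\varphi=\varphi_j$ and $m\ge1$. A form $\eta\in(\Omega^r_L)^{\otimes m}$ satisfies*
$$\mathrm{ord}_w\,\eta\ge m\min(0,w(\varphi))$$
*for all divisorial valuations $w$ of $L$ if and only if $\eta=h\,(ds)^m$ for a polynomial $h$ of degree at most $m(D-r-1)$.*

*Proof.* Necessity follows by testing on the prime divisors of $\mathbb P^r$. Sufficiency is clear if the centre of $w$ lies in $\mathbb A^r$.

Otherwise, let $z$ be a local equation of the hyperplane at infinity at the centre, and write $\varphi=\Phi/z^D$. Let $d\geq0$ be the discrepancy of $w$ over $\mathbb P^r$. Then $\mathrm{ord}_w\,\eta\ge m(d-Dw(z))$, so it suffices to show $d\ge w(\Phi)$.

This is clear if $\Phi$ is a unit. If not, $z$ and $\Phi$ are part of a system of étale coordinates, because the Fermat hypersurface $\sum s_i^D=0$ is smooth. Hence $d\ge w(z)+w(\Phi)-1\ge w(\Phi)$. ∎

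**Proposition 4.2.** *Suppose that $g\in\mathrm{Aut}_{\bar k}\,\mathbb K$ preserves $L$ and carries the model $T_j$ to the model $T_{j'}$. Then $j=j'$ and $g\in\{1,\beta_j\}$.*

*Proof.* By (4.1), after composing with $\beta_j$ we may assume that $g$ carries $\ell$ to $\ell$. Then $g$ is a semilinear automorphism of $\mathbb P^2_L$ carrying $z_j$ to $z_{j'}$. We must show that $g=1$ and $j=j'$.

Put $\gamma=g|_L$, $\varphi=\varphi_j$ and $\varphi'=\varphi_{j'}$. Projective invariance gives $\gamma(I(\varphi))=I(\varphi')$.

*Step 1: $\gamma$ is an automorphism of $\mathbb P^r$.* For $f\in L^*$ let
$$\mathcal A(f)=\{\eta\in(\Omega^r_L)^{\otimes e}:\ \mathrm{ord}_w\,\eta\ge\min(0,w(f))\text{ for all }w\}.$$
Let $Q$ be the denominator of $I$. Then
$$\min(0,w(I(\varphi)))=e\min(0,w(\varphi))-w(Q(\varphi)).$$
By Lemma 4.1, the space $\mathcal A(I(\varphi))$ defines the Veronese embedding of $\mathbb P^r$ of degree $e(D-r-1)$. Since $\gamma$ maps it onto $\mathcal A(I(\varphi'))$, we get $\gamma\in\mathrm{PGL}_{r+1}(\bar k)$. Comparing dimensions, $j$ and $j'$ have the same $D$.

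*Step 2: $\gamma$ is affine.* The multiplicity of a hyperplane in a fibre of $I(\varphi)$ is its multiplicity in a fibre of $\varphi$, times a ramification index of $I$. That index is at most $e<D$. No polynomial $\varphi-\lambda$ is a $D$-th power. So the hyperplane at infinity is the only one whose multiplicity is divisible by the prime $D$. The same holds for $\varphi'$, so $\gamma$ preserves this hyperplane.

*Step 3: $\gamma=1$.* Both $\gamma\varphi$ and $\varphi'$ are polynomials of degree $D$, and $I(\gamma\varphi)=I(\varphi')$. Restrict them to a general line. The degree $[\bar k(\varphi',\gamma\varphi):\bar k(\varphi')]$ then divides $D$ and is at most $e$, so it is 1. Thus $\gamma\varphi=\lambda\varphi'+\mu$ on this line, for constants $\lambda\neq0$ and $\mu$. The image of $(\varphi',\gamma\varphi)\colon\mathbb A^r\to\mathbb A^2$ is an irreducible curve, so the identity holds on $\mathbb A^r$.

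The linear part of $\gamma$ preserves $\sum s_i^D$ up to a scalar. So it preserves the span of the partial derivatives $s_i^{D-1}$. Since $D-1$ is not a power of the characteristic, the only $(D-1)$-th powers of linear forms in this span are multiples of the $s_i^{D-1}$. So the linear part is a monomial matrix.

The terms of degree $D-1$ show that the translation part vanishes. The terms of degrees $2i$ and $2i+1$ show that $\gamma(s_i)=s_i$ and $\lambda=1$. The linear terms then give $j=j'$.

*Step 4: $g=1$.* Now $g$ lies in the stabiliser of $z_j$ in $\mathrm{PGL}_3(L)$. This group acts faithfully on the eight geometric points and commutes with the transitive Galois action. So it acts freely, and its order divides 8.

If it is nontrivial, it contains an involution. Over $\bar L$ this is a reflection, or a transvection in characteristic 2. In either case the invariant quadratic forms have dimension at least 4. One of them vanishes on three orbits, hence on six of the eight points. This contradicts general position. ∎

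## 5. A local inequality

Call a local ring $(R,\mathfrak m)$ of a $\bar k$-variety *admissible* if it is of one of two types:

* it is regular of dimension at most 3; or
* it is a *double point* $R=S/(\Psi)$, where $(S,\mathfrak n)$ is regular with regular system of parameters $x,y,z,\pi$, and $\Psi\equiv xy+z^2\pmod{\pi\mathfrak n+\mathfrak n^3}$.

*The local rings of the blow-up of $\mathfrak m$ along its exceptional divisor $E$ are again admissible.* Only double points need an argument. There $E$ is an integral quadric surface over the residue field, and the blow-up is regular wherever $E$ is regular. After a linear change of $x$ and $y$, the quadric is $xy+z^2+c\pi z+d\pi^2=0$. It is regular unless $z^2+cz+d$ is a square over the residue field. In that case we may assume $c=d=0$. The only non-regular point of $E$ is then the origin of the $\pi$-chart, where the blow-up has an equation $x_1y_1+z_1^2+\pi\Psi'=0$. This point is regular or a double point.

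The multiplicity of $R$ is $\deg E$, which is 1 or 2. The discrepancy of $E$ is $\dim R-1$ at a regular point and 1 at a double point. We write $d_R(v)$ for the discrepancy of a divisorial valuation $v$ over $R$.

For a prime cycle $\Gamma$ of codimension 2 in $\operatorname{Spec}R$, let $\operatorname{mult}\Gamma$ be the multiplicity of its local ring, and extend linearly. If $\dim R=2$, the closed point has multiplicity 1. We use two elementary facts about curves.

* Multiplicity does not increase under blowing up.
* **(M)** On an integral projective curve over an infinite field, every closed point has multiplicity at most the degree of any ample globally generated line bundle.

For (M), map the curve finitely to $\mathbb P^1$ by two general sections and pull back a uniformiser.

**Lemma 5.1.** *Let $v$ be a divisorial valuation dominating an admissible ring $R$, and let $a>0$. Let $f,g\in R$ be nonzero with no common prime divisor. Let $Z$ be the codimension 2 cycle of $R/(f,g)$, and put $v(f,g)=\min(v(f),v(g))$.*

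1. *If $\dim R\le2$ and $\operatorname{mult}Z\le a^2$, then $v(f,g)\le a\,d_R(v)$.*
2. *Suppose $Z=Z'+Z''$ with $Z',Z''$ effective, $\operatorname{mult}Z'\le a^2$, and $Z'=0$ if $\dim R\le2$. If $0\neq\pi\in R$ vanishes on $Z''$, then*
$$v(f,g)-a\,d_R(v)\le\frac{v(\pi)\operatorname{mult}Z''}{4a}.$$

*Proof.* Let $R=R_0\subset R_1\subset\dots\subset R_h=\mathcal O_v$ be the local rings at the successive centres of $v$. For $i<h$ introduce the following notation.

* $E_i$ is the exceptional divisor of the blow-up of $R_i$, with local equation $\varepsilon_i\in R_{i+1}$.
* $\delta_i$ is its discrepancy, $\mu_i$ is its degree, and $p_i=v(\varepsilon_i)=v(\mathfrak m_i)$.
* Starting from $(f_0,g_0)=(f,g)$, let $\nu_i$ be the smaller of the orders of $f_i,g_i$ along $E_i$, and put $(f_{i+1},g_{i+1})=\varepsilon_i^{-\nu_i}(f_i,g_i)$.

Let $Z_i$ be the codimension 2 cycle of $R_i/(f_i,g_i)$. We have $p_{i+1}\le p_i$ and
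$$v(f,g)=\sum p_i\nu_i,\qquad d_R(v)=\sum p_i\delta_i. \tag{5.1}$$

If $\dim R_i=2$, the usual blow-up formula gives
$$\operatorname{mult}Z_i\ge\nu_i^2+\operatorname{mult}Z_{i+1}. \tag{5.2}$$
Under the hypotheses of (1) this gives $\nu_i\le a$ for all $i$, and (1) follows from (5.1).

For a prime cycle $\Gamma$ of codimension 2 in $\operatorname{Spec}R_i$, put
$$\|\Gamma\|_i=\sum_{i\le u<h}p_u\operatorname{mult}\Gamma_u,$$
where $\Gamma_u$ is the strict transform in $\operatorname{Spec}R_u$, or zero if that is empty. Extend linearly. If $0\ne\psi\in R_i$ vanishes on $\Gamma$, then
$$\|\Gamma\|_i\le v(\psi)\operatorname{mult}\Gamma. \tag{5.3}$$
This follows by descending induction on $i$: write $\psi=\varepsilon_i\psi_1$, and note that $\psi_1$ vanishes on $\Gamma_{i+1}$.

We claim that
$$\|Z_i\|_i\ge p_i\mu_i\nu_i^2+\|Z_{i+1}\|_{i+1}. \tag{5.4}$$
In dimension 2 this follows from (5.2) and $p_{i+1}\le p_i$.

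In dimension 3, subtract $\nu_iE_i$ from the pull-backs of $\operatorname{div}f_i$ and $\operatorname{div}g_i$, and intersect the two resulting divisors. The intersection cycle is $\widetilde Z_i+Y$, where $\widetilde Z_i$ is the strict transform and $Y\ge0$ is supported in $E_i$. Intersecting with $E_i$ gives
$$\operatorname{mult}Z_i=\mu_i\nu_i^2+\deg Y.$$
The cycle $Z_{i+1}$ is the localisation of $\widetilde Z_i+Y$. By (5.3) with $\psi=\varepsilon_i$, and by (M), we have $\|Y\|_{i+1}\le p_i\deg Y$. Therefore
$$\|Z_i\|_i=p_i\mu_i\nu_i^2+p_i\deg Y+\|\widetilde Z_i\|_{i+1}\ge p_i\mu_i\nu_i^2+\|Z_{i+1}\|_{i+1},$$
which proves (5.4).

Put $p^*=\sum_{\dim R_i=3}p_i$. The strict transforms of $Z'$ occur only in rings of dimension 3. So (5.3) and (5.4) give
$$\sum p_i\mu_i\nu_i^2\le\|Z\|_0\le a^2p^*+v(\pi)\operatorname{mult}Z''. \tag{5.5}$$
For every real $\nu$ we have
$$\nu^2\ge4a(\nu-a),\qquad \nu^2\ge4a(\nu-2a)+a^2,\qquad 2\nu^2\ge4a(\nu-a)+a^2.$$
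Apply these respectively to the rings of dimension 2, the regular rings of dimension 3, and the double points. By (5.1), the left side of (5.5) is at least $4a\big(v(f,g)-a\,d_R(v)\big)+a^2p^*$. This proves (2). ∎

## 6. Adjoint forms

A *system* is a nonzero finite-dimensional $\bar k$-subspace $V\subset\mathbb K$. For a valuation $v$, let $v(V)$ be the minimum of $v$ on $V$. The product $VV'$ is the span of the products, so $v(VV')=v(V)+v(V')$.

On a normal projective model $Y$ of $\mathbb K$, over $\bar k$ or over a subfield such as $L$, put
$$M_Y(V)=-\sum_\Gamma\mathrm{ord}_\Gamma(V)\,\Gamma,$$
the sum being over the prime divisors of $Y$. Then $V$ spans a subsystem of $|M_Y(V)|$ without fixed components.

**Proposition 6.1.** *Let $T=T_j$, and let $V$ be a system with $M_T(V)\sim-aK_T$, where $a\ge1$. There are $m\ge1$ and a nonzero form $\omega\in(\Omega^n_{\mathbb K})^{\otimes am}$ such that each of the forms*
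$$\omega'=\omega,\ s_1^{am}\omega,\ \dots,\ s_r^{am}\omega$$
*satisfies $\mathrm{ord}_v\,\omega'\ge m\,v(V)$ for every divisorial valuation $v$ of $\mathbb K$.*

*Proof.* Write $t=\varphi_j$. Choose $\theta\in(\Omega^2_{\mathbb K/L})^{\otimes a}$ with divisor $-M_T(V)$ on $T$. Then $V\theta^{-1}\subset H^0(T,-aK_T)$ has no fixed component. Choose $f,g\in V$ such that the curves defined by $f\theta^{-1}$ and $g\theta^{-1}$ have no common component. They meet in a scheme of length $a^2$.

Choose $b\geq1$ with $b\mathcal L$ very ample. A general member $A\in|b\mathcal L|$, pulled back to $T$, avoids that finite scheme. Put $m=2ab$.

*Step 1: a resultant.* For a divisorial valuation $w$ of $L$, let $\mathcal X_w$ be the base change of $\mathcal X$ to $\mathcal O_w$. Let $D_f,D_g$ be the Cartier divisors on $\mathcal X_w$ of the rational sections $f\theta^{-1},g\theta^{-1}$ of $a\mathcal N$. The supports of $D_f,D_g,A$ meet only in the special fibre. So there is an intersection number
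$$i_w=(D_f\cdot D_g\cdot A)_w\in\mathbb Z,$$
the degree being taken over the residue field of $w$. We claim that there is $\rho\in L^*$ such that, for all $w$,
$$i_w=w(\rho)+2Na^2b\,\min(0,w(t)). \tag{6.1}$$

Let $S$ be a normal projective model of $L$ on which $t$ is a morphism. The map $t\colon S\to\mathbb P^1$ is flat. On $\mathcal X\times_{\mathbb P^1}S$, the product of the three Cartier divisors is supported over a proper closed subset of $S$. Its push-forward is the Weil divisor $\sum i_w\,w$, summed over the prime divisors of $S$.

Flat pull-back commutes with proper push-forward and with first Chern classes [Fu, Chapters 1–2]. So by (3.1) this divisor is linearly equivalent to $-2Na^2b\,t^*(\infty)$. This gives (6.1) for the prime divisors of $S$, with $\rho$ unique up to $\bar k^*$. A function $\rho$ that works for a model dominating $S$ also works for $S$. Since every $w$ appears on such a model, (6.1) holds for all $w$.

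*Step 2: the forms.* Let $\eta$ be one of $ds,\ s_1ds,\dots,s_rds$, and put
$$\omega_\eta=\rho\,(\eta^{a}\theta)^m\in(\Omega^n_{\mathbb K})^{\otimes am}.$$
With $\omega=\omega_{ds}$, these are the forms in the statement. It suffices to show that $\mathrm{ord}_v\,\omega_\eta\ge m\,v(f,g)$ for every $v$.

Suppose first that $v$ is trivial on $L$, and let $R$ be the local ring of its centre on $T$. Write $\theta=u\theta_0$, with $\theta_0$ a local generator. Then $\mathrm{ord}_v(\eta^a\theta)=a\,d_R(v)+v(u)$ and $v(\rho)=0$. The required inequality is Lemma 5.1(1), applied to $f/u$ and $g/u$.

*Step 3: vertical valuations.* Now let $v|_L=v(\pi)\,w$, where $w$ is divisorial with uniformiser $\pi$. The centre of $v$ on $\mathcal X_w$ lies in the special fibre $X_0$. This fibre is smooth apart from rational points of type $A_1$. At such a point the tangent cone is $xy+z^2$, in every characteristic. So the local ring $R$ of the centre is admissible.

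Write $D_f=D_f'+c_wX_0$ and $D_g=D_g'+c_wX_0$, where $c_w$ is the smaller of the two orders along $X_0$. The divisors $D'_f,D'_g$ are effective and have no common component. Split their intersection cycle as $Z'+Z''$, with $Z''$ in $X_0$ and $Z'$ horizontal. Put $\Delta=\mathcal N\cdot Z''$.

The divisor $X_0$ is principal, and $A$ meets $Z'$ properly. Therefore
$$i_w=2ab\,c_w+A\cdot Z'+b\Delta\ \ge\ m\Big(c_w+\frac{\Delta}{2a}\Big). \tag{6.2}$$

The cycle $Z'$ has degree $a^2$ over $\mathcal O_w$, so its multiplicity at the centre is at most $a^2$. It misses the centre unless that is a closed point. Since $-2K_{X_0}$ is ample and globally generated, (M) shows that $Z''$ has multiplicity at most $2\Delta$ at the centre. Lemma 5.1(2) and (6.2) give
$$\min(v(D_f),v(D_g))-a\,d_R(v)\le v(\pi)\Big(c_w+\frac{\Delta}{2a}\Big)\le\frac{v(\pi)\,i_w}{m}. \tag{6.3}$$

Write $\theta=u\theta_0$, where $\theta_0$ generates $\omega_{\mathcal X_w/\mathcal O_w}^{\otimes a}$ at the centre. Then $v(D_f)=v(f)-v(u)$, and similarly for $g$. The canonical module of $R$ is the product of $\Omega^r_{\mathcal O_w/\bar k}$ and $\omega_{\mathcal X_w/\mathcal O_w}$, as one checks on the smooth locus of the fibration. Hence
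$$\mathrm{ord}_v(\eta^a\theta)=a\,v(\pi)\,\mathrm{ord}_w\,\eta+a\,d_R(v)+v(u).$$
Combining this with (6.3) and (6.1) gives
$$\begin{aligned}\mathrm{ord}_v\,\omega_\eta-m\,v(f,g)&\ge v(\pi)\big(w(\rho)+am\,\mathrm{ord}_w\,\eta-i_w\big)\\&=am\,v(\pi)\big(\mathrm{ord}_w\,\eta-N\min(0,w(t))\big).\end{aligned}$$
By Lemma 4.1, $\mathrm{ord}_w\,\eta\ge\min(0,w(t))\ge N\min(0,w(t))$. So the right side is nonnegative. ∎

We record how the proposition will be used. Let $Y$ be a smooth projective model of $\mathbb K$, either over $\bar k$ or over a subfield $L'=g(L)$ with $g\in G$. In the second case, a nonzero element of $\Omega^r_{L'}$ identifies pluricanonical forms of $\mathbb K$ with those of $Y/L'$. For each of the forms $\omega'$ we obtain
$$\operatorname{div}_Y\omega'+mM_Y(V)\ \ge0,\qquad\text{a divisor of class } m\big(aK_Y+M_Y(V)\big). \tag{6.4}$$

## 7. Walls

Let $W_j$ be the pair $(L,T_j)$, consisting of a subfield of $\mathbb K$ and a model of $\mathbb K$ over it. A *wall* is a pair $gW_j$ with $g\in G$ and $j\in J$. By transport of structure, (4.1) and Proposition 6.1 hold for every wall.

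For each wall $W=(L',T')$, choose one of the two generators $\xi$ of $K_{T'}^\perp$, and write
$$M_{T'}(V)\sim-a_W(V)\,K_{T'}+b_W(V)\,\xi .$$
The integers $a_W(V)$ and $b_W(V)$ are additive under products of systems. The class $M_{T'}(V)$ is nef, so
$$a_W(V)\ge0,\qquad a_W(V)^2\ge8\,b_W(V)^2. \tag{7.1}$$

Call $V$ *birational* if the ratios of its elements generate $\mathbb K$. Products of birational systems are birational. For birational $V$ we have
$$a_W(V)\ge3. \tag{7.2}$$
Indeed, otherwise (7.1) gives $b_W(V)=0$, and no subsystem of $|-aK_{T'}|$ with $a\le2$ defines a birational map.

**Proposition 7.1.** *If $V$ is birational and $b_W(V)=b_{W'}(V)=0$, then $W=W'$.*

*Proof.* Put $a=a_W(V)$ and $a'=a_{W'}(V)$. By symmetry and the action of $G$, we may assume that $a\ge a'$ and $W=(L,T)$ with $T=T_j$. Write $W'=(L',T')$.

Apply (6.4) with $Y=T'$. The effective divisors obtained have class $m(a-a')K_{T'}$. Since $-K_{T'}$ is ample, $a=a'$ and these divisors are all zero. So each $s_i$ has trivial divisor on $T'$, and hence $s_i\in L'$. Thus $L\subset L'$. Both fields are algebraically closed in $\mathbb K$ and have transcendence degree $r$, so $L=L'$.

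The rest is the Noether–Fano argument for surfaces. Take a regular surface $Y$ over $L$ that dominates $T$ and $T'$ and on which $V$ has no base points. Both $Y\to T$ and $Y\to T'$ are compositions of blow-ups of closed points.

Let $E_i$ be the total transforms of the exceptional curves of $\psi\colon Y\to T$. Write
$$M_Y(V)\sim-a\psi^*K_T-\sum m_iE_i.$$
Since $V$ is birational, $0<M_Y(V)^2\le a^2-\sum m_i^2$. So $m_i<a$ for all $i$, and
$$aK_Y+M_Y(V)\sim\sum(a-m_i)E_i$$
is an effective divisor whose support is the whole exceptional locus of $\psi$. Being exceptional, it is the only member of its linear system.

The same argument applies to $Y\to T'$, with the same class $aK_Y+M_Y(V)$. So the two morphisms contract the same curves, and $T=T'$. ∎

Let $H=\langle1,s_1,\dots,s_r,x,y\rangle$ be the system of hyperplanes, and let $\Omega=G\cdot H$. Each element of $\Omega$ is birational and defines a model $\mathbb P^n$ of $\mathbb K$. We say that $W$ *separates* $H_1,H_2\in\Omega$ if $b_W(H_1)\,b_W(H_2)<0$.

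**Proposition 7.2.**

1. *For every wall $W$, the function $b_W$ does not vanish on $\Omega$. So $W$ divides $\Omega$ into two sides.*
2. *Only finitely many walls separate two given elements of $\Omega$. If $\deg g<3(n+1)$, no wall separates $H$ and $gH$.*
3. *For distinct walls $W,W'$, some side of $W$ is disjoint from some side of $W'$.*
4. *$W_j$ is the only wall separating $H$ and $\beta_jH$, and $\beta_j$ exchanges its two sides.*

*Proof.* Let $H_1,H_2\in\Omega$, and let $d\geq1$ be the degree of $H_2$ on the model $\mathbb P^n$ defined by $H_1$. Suppose that $V=H_1^pH_2^q$ satisfies $b_W(V)=0$, with $p\ge1$ and $q\ge0$. Applying (6.4) on this $\mathbb P^n$ gives
$$(n+1)\big(p\,a_W(H_1)+q\,a_W(H_2)\big)\le p+qd. \tag{7.3}$$

(1) By (7.2), inequality (7.3) is impossible when $q=0$.

(2) If $W$ separates $H_1$ and $H_2$, take $p=|b_W(H_2)|$ and $q=|b_W(H_1)|$. Then (7.3) and (7.2) give
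$$3\le a_W(H_2)\le d/(n+1).$$
This proves the second assertion. By symmetry $a_W(H_1)$ is also bounded, so by (7.1) only finitely many pairs $(p,q)$ occur. By Proposition 7.1, each pair comes from at most one wall.

(3) Otherwise the image of $(b_W,b_{W'})\colon\Omega\to\mathbb Z^2$ meets all four open quadrants. Then the origin is a nontrivial combination of four image points with nonnegative integer coefficients. The corresponding product of systems contradicts Proposition 7.1.

(4) On $T=T_j$, the system $H$ has class $\ell=-3K_T+\xi$, and $\beta_jH$ has class $-3K_T-\xi$. So $W_j$ separates them, and $\beta_j$ exchanges its sides by (4.1).

Suppose that a wall $W$ separates them. Choose $p,q\ge1$ such that $V=H^p(\beta_jH)^q$ satisfies $b_W(V)=0$. By (7.2), $a=a_W(V)\ge3(p+q)$. Apply (6.4) for the wall $W$, with $Y=T$. It shows that a positive multiple of
$$\big(a-3(p+q)\big)K_T+(p-q)\xi$$
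is effective. This class has nonpositive degree against the ample class $-K_T$, so it is zero. Hence $p=q$ and $b_{W_j}(V)=0$. Proposition 7.1 gives $W=W_j$. ∎

## 8. Proofs of the main results

### Proof of Theorem A

Let $d(H_1,H_2)$ be the number of walls separating $H_1$ and $H_2$. By Proposition 7.2 this is a $G$-invariant pseudometric on $\Omega$. So
$$G_0=\{g\in G:\ d(H,gH)=0\}$$
is a subgroup. It contains all elements of degree less than $3(n+1)$, and none of the $\beta_j$. Call the side of a wall that contains $H$ its *near* side, and the other its *far* side.

*Generation.* We show by induction on $d(H,gH)$ that $g$ lies in the group generated by $G_0$ and the $\beta_j$. Suppose $d(H,gH)>0$. Among the walls separating $H$ and $gH$, choose $W=hW_j$ whose near side is minimal for inclusion.

By Proposition 7.2(4), $W$ is the only wall separating $hH$ and $h\beta_jH$. Replacing $h$ by $h\beta_j$ if necessary, we may assume that $hH$ is on its near side.

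We claim that $h\in G_0$. If not, some wall $W'\ne W$ separates $H$ from $hH$, and therefore also from $h\beta_jH$. The points $H$, $hH$, $h\beta_jH$ occupy three of the four intersections of a side of $W$ with a side of $W'$. By Proposition 7.2(3), the fourth is empty: the near side of $W'$ misses the far side of $W$. So $W'$ separates $H$ from $gH$, and its near side is strictly smaller than that of $W$. This contradicts minimality.

Thus $W$ is the only wall separating $H$ and $h\beta_jH$, and
$$d(H,\beta_jh^{-1}gH)=d(h\beta_jH,gH)=d(H,gH)-1.$$
This completes the induction.

*No relations.* For $h\in G_0$ and $j\in J$, let $U(h,j)$ be the far side of $hW_j$. By Proposition 4.2, distinct pairs $(h,j)$ give distinct walls.

The wall $hW_j$ is the only one separating $H$ and $h\beta_jH$. So for two distinct pairs, the points $H$, $h\beta_jH$, $h'\beta_{j'}H$ occupy the three intersections of sides other than $U(h,j)\cap U(h',j')$. By Proposition 7.2(3), the sets $U(h,j)$ are pairwise disjoint.

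None of these sets meets $G_0H$. We have $h'U(h,j)=U(h'h,j)$ for $h'\in G_0$, and $\beta_j$ maps the complement of $U(1,j)$ into $U(1,j)$.

Consider a reduced word
$$g=h_0\beta_{j_1}h_1\beta_{j_2}\cdots\beta_{j_m}h_m,\qquad m\ge1,\quad h_i\in G_0,$$
where reduced means that $(h_i,j_{i+1})\ne(1,j_i)$ for $0<i<m$. Applying its letters from right to left gives $gH\in U(h_0,j_1)$. Hence $g\ne1$, and the product is free. ∎

### Proof of Corollary B

Write $G=G_0*B$, with $B=\ast_{j\in J}\langle\beta_j\rangle$. We use standard properties of free products [Se, Chapter I].

(1) For $n\ge3$, the group $G$ surjects onto $\mathbb Z/2$. The case $n=2$ is [Lo]. By [BZ], the group is topologically simple for infinite $k$ and discrete for finite $k$.

(2) The action of $G$ on its Bass–Serre tree is non-elementary and has trivial edge stabilisers, so $G$ is acylindrically hyperbolic. Since $J$ is infinite, deleting one factor $\langle\beta_j\rangle$ gives both a proper quotient and a proper subgroup isomorphic to $G$. The kernel of the map $B\to\mathbb Z/2$ sending every $\beta_j$ to 1 is free of rank $|J|$. Its preimage in $G$ is the required subgroup of index two.

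(3) The kernel $\Lambda$ of $G\to G_0\times B$ is a nonabelian free group meeting $G_0$ trivially. Its nontrivial elements are not conjugate into a factor, so they have infinite cyclic centralisers in $G$. A simple normal subgroup of $G$ would either lie in $\Lambda$ or centralise $\Lambda$. In both cases it would be free, which is impossible.

(4) Every permutation of $J$ defines an automorphism of $G$ that is the identity on $G_0$. A composition of inner and field automorphisms is conjugation by an automorphism $\alpha$ of the field $k(s_1,\dots,s_r,x,y)$. It suffices to show that $\alpha=1$ if $\alpha$ commutes with $G_0$.

Let $L'=k(s_1,\dots,s_r,x)$. Consider the $L'$-automorphisms $y\mapsto y+u$ and $y\mapsto uy$, for $u\in L'^*$. In a free product, $gG_0g^{-1}\cap G_0\ne1$ implies $g\in G_0$. The translations commute with the linear map $y\mapsto y+1$, so they lie in $G_0$. The scalings normalise the group of translations, so they lie in $G_0$ too.

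Thus $\alpha$ preserves the fixed field $L'$ of the translations, and $\alpha(y)=R(y)$ for a Möbius transformation $R$ over $L'$. The commutation relations read
$$R(y+u)=R(y)+\alpha(u),\qquad R(uy)=\alpha(u)R(y).$$
The first shows that $R$ is affine. Taking $u=1$ shows that its slope is 1, and then $\alpha(u)=u$ for all $u$. The second gives $R(y)=y$. So $\alpha=1$. ∎
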